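\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{claim}{\par\smallskip\noindent\underline{Claim:}\space}{\par}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hfill$\blacksquare$\par\smallskip}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\VC{\mathbf{V}}
\def\Zon{\mathcal{Z}}
\def\Til{\operatorname{Til}}
\def\Ext{\operatorname{Ext}}
\def\sign{\operatorname{sign}}
\def\wt{\operatorname{wt}}
\def\cone{\operatorname{cone}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Zonotopal tilings and saddle spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a zonotope in $\R^d$ \emph{generic} if any $d$ of its $n$ generators are linearly independent. We prove that for $n=d+4$ the proper tilings of a generic zonotope form a poset homotopy equivalent to $S^3$, and that its fine tilings are connected by mutations. For each $r\geq5$ we construct a generic zonotope with $n=d+r$ for which this poset is disconnected. Thus the extension space conjecture for uniform oriented matroids holds exactly in ranks at most four. In the proof, a tiling becomes a polyhedral surface in $S^3$, which is tightened until it is flat.
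\end{abstract}

\maketitle

\section{Introduction}

In 1993, Sturmfels and Ziegler~\cite{SZ} studied the \emph{extension space conjecture}: the one-element extensions of a realizable oriented matroid of rank $r$ form a poset homotopy equivalent to $S^{r-1}$. By the Bohne--Dress theorem, this is the generalized Baues problem for zonotopal tilings~\cite{BKS,Reiner}. Its most basic part asks whether the fine tilings of a zonotope are connected by local moves, called \emph{mutations}. For cyclic zonotopes this was proved by Ziegler~\cite{Ziegler}. Galashin~\cite{Galashin} showed that the horizontal sections of the three-dimensional cyclic tilings are dual to plabic graphs, and that mutations induce Postnikov's moves on them. Connectivity under mutations then became a hypothesis in the theory of separation for arbitrary zonotopes~\cite[Section~2]{GP}.

Let us state the problem precisely. Let $\VC$ be a configuration of $n$ vectors spanning $\R^d$, let $\Zon_\VC$ be the Minkowski sum of the corresponding segments, and put $r:=n-d$. Denote by $\Til(\VC)$ the set of zonotopal tilings of $\Zon_\VC$ with more than one top-dimensional tile, ordered by refinement. The conjecture says that $\Til(\VC)\simeq S^{r-1}$. We call $\VC$ \emph{generic} if any $d$ of its vectors are independent, that is, if its oriented matroid is uniform.

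\begin{theorem}[see \cite{SZ,Liu}]\label{thm:known}\leavevmode
\begin{enumerate}
\item If $r\leq3$ or $d\leq2$ then $\Til(\VC)\simeq S^{r-1}$.
\item There is a configuration with $d=3$ for which $\Til(\VC)$ is disconnected.
\end{enumerate}
\end{theorem}

The second part is Liu's counterexample. It is a randomized construction with a very large number of parallel vectors, so it decides neither the generic case nor any small rank. In rank four the sweeping method of~\cite{SZ} breaks down, and Mn\"ev and Richter-Gebert~\cite{MRG} found \emph{non-realizable} uniform oriented matroids of this rank with disconnected extension spaces.

Our two main results decide the generic case in every rank.

\begin{theorem}\label{thm:four}
If $\VC$ is generic and $r=4$ then $\Til(\VC)\simeq S^3$, and any two fine zonotopal tilings of $\Zon_\VC$ are connected by mutations.
\end{theorem}

\begin{theorem}\label{thm:five}
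For every $r\geq5$ there is a generic configuration $\VC$ of $4r-5$ vectors in $\R^{3r-5}$ such that $\Til(\VC)$ is disconnected and the fine tilings of $\Zon_\VC$ are not connected by mutations.
\end{theorem}

In particular, the conjecture already fails for a uniform oriented matroid of rank $5$ on $15$ elements.

\begin{remark}
We do not settle the non-generic case of rank four. The main obstacle is Lemma~\ref{lemma:sphere}, which uses genericity in an essential way.
\end{remark}

Section~\ref{sect:background} recalls the dual description of tilings and a theorem of Segre on spherical curves. Section~\ref{sect:surfaces} turns tilings into polyhedral surfaces. Theorems~\ref{thm:four} and~\ref{thm:five} are proved in Sections~\ref{sect:four} and~\ref{sect:five}.

\section{Background}\label{sect:background}

\subsection{Zonotopal tilings}

The linear dependencies of $\VC$ form an $r$-dimensional space, on which the $n$ coordinates are linear forms. The configuration is generic if and only if any $r$ of these forms are independent, and every such family of forms arises in this way.

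More generally, consider linear forms spanning $(\R^r)^*$ such that any $r-1$ of them are independent. Their zero sets cut $S^{r-1}$ into convex \emph{cells}. The cells of dimension $0$ and $1$ are \emph{vertices} and \emph{edges}. A \emph{line} is a great circle cut out by $r-2$ of the forms.

\begin{definition}
A \emph{localization} is a map $\sigma$ from the vertices to $\{+,-,0\}$ whose restriction to each line is the sign of a linear form. It is \emph{fine} if it vanishes nowhere. We write $\sigma\leq\tau$ if $\sigma(v)\in\{0,\tau(v)\}$ for all $v$, and denote the poset of nonzero localizations by $\Ext$.
\end{definition}

We use the Bohne--Dress theorem together with Las Vergnas' description of one-element extensions.

\begin{theorem}[see {\cite[Sections 2.2, 7.1, 7.2]{Book}}]
For generic $\VC$, the poset $\Til(\VC)$ is anti-isomorphic to $\Ext$. Fine tilings correspond to fine localizations, and a mutation changes the signs at one antipodal pair of vertices.
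\end{theorem}

For $r=4$ we call the zero sets of the forms \emph{planes}. Given a fine localization, a cell is \emph{mixed} if it has vertices of both signs. The topological representation theorem~\cite[Chapter~5 and Section~7.1]{Book} provides a pseudosphere $\Delta\cong S^2$ which meets exactly the mixed cells. The mixed cells of dimension $1,2,3$ give the vertices, edges and faces of a regular cell decomposition of $\Delta$. Each plane meets $\Delta$ in a cycle that divides it into two discs.

\subsection{Spherical polygons}

\begin{theorem}[Segre~\cite{Segre}, see also \cite{Ghomi}]\label{thm:segre}
A smooth simple closed curve on $S^2$ that lies in no closed hemisphere has at least four points of zero geodesic curvature.
\end{theorem}

Let $c$ be a simple closed geodesic polygon on $S^2$ other than a great circle. Its \emph{sides} are its maximal geodesic arcs. Each corner has a sign, according to whether $c$ turns left or right there. Give a side weight $1$ if its two corners have opposite signs, weight $2$ if they have the same sign and its length is at least $\pi$, and weight $0$ otherwise. Let $\wt(c)$ be the total weight.

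\begin{lemma}\label{lemma:polygon}
If $c$ lies in no open hemisphere then $\wt(c)\geq4$. If moreover $\wt(c)=4$ and $c$ has a side of weight $2$ and length exactly $\pi$, then $c$ with the two ends of this side removed lies in an open hemisphere.
\end{lemma}

\begin{proof}
Let $s$ be the number of sides of weight $1$. Suppose first that $c$ lies in no closed hemisphere. Round off its corners and apply a normal variation $\varepsilon\varphi$. On the straight parts this produces curvature $\varepsilon(\varphi''+\varphi)+O(\varepsilon^2)$, and $\varphi''+\varphi$ can be prescribed freely near each of them. So we can make the curvature vanish exactly $s$ times, and $s\geq4$ by Theorem~\ref{thm:segre}.

Now let $c$ lie in the closed upper hemisphere. The components of the equator minus $c$ are called \emph{gaps}. Each has length at most $\pi$, since otherwise we could tilt the equator away from $c$. Each gap bounds, together with an arc of $c$, a pocket outside $c$ in the upper hemisphere. The corners at the two ends of this arc are convex for the inside of $c$.

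Measure longitude around the axis through an end of the gap, with the gap at longitude $0$, and maximize it over the arc. Either we find a corner that is convex for the pocket, so that the arc has two sides of weight $1$, or the gap has length $\pi$ and the arc is a semicircle, of weight $2$. Thus every gap contributes at least $2$. If there is only one gap then the rest of the equator is a side of weight $2$. Hence $\wt(c)\geq4$.

Under the additional assumptions we have $s\leq2$, so $c$ lies in a closed hemisphere. Its equator passes through the ends $\pm a$ of the given side. Suppose that $c$ meets both open half-equators between $a$ and $-a$. Then all gaps are shorter than $\pi$, so $s\leq 2$ allows only one gap. The given side is then neither the arc over this gap nor the rest of the equator, which is absurd. Thus $c$ misses one of the half-equators, and a small rotation of the equator around $\pm a$ finishes the proof.
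\end{proof}

\section{Zonotopal tilings as polyhedral surfaces}\label{sect:surfaces}

In this section and the next, $\VC$ is generic and $r=4$. By Theorem~\ref{thm:known} we may assume $n\geq6$. Each line lies in two planes, and each vertex lies on three planes and three lines.

Here is the idea of the proof. We mark the points where a pseudosphere crosses the lines and join them by geodesics. This draws a closed curve on each plane, and we decrease the total length of these curves. The process can only stop at a surface with no convex vertex, and an antipodally symmetric surface at which it stops turns out to be a great sphere. The length is that of the PL minimal surfaces of Jaco and Rubinstein~\cite{JR}, and the conclusion is a discrete counterpart of Almgren's theorem~\cite{Almgren} that minimal spheres in $S^3$ are equators.

\subsection{A compact model}

Let $z=(z_L)$ assign to each line $L$ a linear form on its span. Put $\|z_L\|:=\sum_v|z_L(v)|$, summing over the vertices of $L$.

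\begin{definition}
Let $Y$ be the compact set of all $z$ such that $\max_L\|z_L\|=1$ and, for every vertex $v\in L\cap L'$,
\begin{itemize}
\item[(Y1)] $z_L(v)z_{L'}(v)\geq0$;
\item[(Y2)] if $\|z_L\|<\|z_{L'}\|$ then $z_{L'}(v)=0$.
\end{itemize}
Put $f_z(v):=\sum_{L\ni v}z_L(v)$ and $\sigma_z:=\sign f_z$.
\end{definition}

If $z_L=0$ then $\sigma_z$ vanishes on $L$. Otherwise it agrees with $\sign z_L$ on $L$ except possibly at one antipodal pair. Thus $\sigma_z\in\Ext$.

\begin{lemma}\label{lemma:contractible}
For each $\tau\in\Ext$, the closed set $Y_\tau:=\{z\in Y\mid\sigma_z\leq\tau\}$ is contractible.
\end{lemma}

\begin{proof}
Choose forms $a_L$ with $\sign a_L=\tau|_L$, of norm $1$ unless $\tau|_L=0$. The norm is additive on forms whose sign is $\leq\tau|_L$. So the homotopy
\[z_L+\max(s-\|z_L\|,0)\,a_L,\qquad 0\leq s\leq1,\]
raises $\|z_L\|$ to $\max(\|z_L\|,s)$ whenever $\tau|_L\neq0$. It does not change forms of norm larger than $s$, and hence stays in $Y_\tau$. Follow it by the linear homotopy to $a$.
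\end{proof}

By (Y2), no line meets two lines of smaller norm in different antipodal pairs. This has two consequences.
\begin{itemize}
\item In each plane $H$, all lines but at most one have the same norm $w_H:=\max_{L\subset H}\|z_L\|$.
\item The set of \emph{short} lines, those of norm less than $1$, is empty, or is a single line, or consists of all lines of one plane.
\end{itemize}
For the second statement, note that a line joining two disjoint short lines is short, and that a plane with two short lines has only short lines. Given such a plane and one more short line, we get two such planes, and then all lines are short, which is impossible. Applied to the point $a$ above, this also describes the lines on which a nonzero localization vanishes.

\subsection{The surface and its energy}

Fix $z\in Y$ and a fine localization $\sigma\geq\sigma_z$. One exists: replace the zeros of $\sigma_z$ by the signs of a generic linear form. Each line $L$ has two mixed edges, which are antipodal and disjoint. On each of these closed edges we \emph{mark} the zero of $z_L$. If $z_L=0$, we mark any antipodal pair of points on them.

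Define $\Psi:\Delta\to S^3$ as follows. Send the vertices of $\Delta$ to the marks and its edges to geodesic segments, possibly of length zero. Extend over each face by coning from the normalized sum of its marks. Let $\Sigma:=\Psi(\Delta)$, and let $\gamma_H$ be the image of the cycle $\Delta\cap H$. Clearly $\Sigma=-\Sigma$.

\begin{lemma}\label{lemma:sphere}
The fibers of $\Psi$ are points, arcs or discs. The set $\Sigma$ is a topological sphere, and each $\gamma_H$ is a simple closed curve.
\end{lemma}

\begin{proof}
We describe the fiber over $\xi\in\Sigma$ according to the open cell containing $\xi$. Recall that a line has at most one mixed edge at a given vertex.

If $\xi$ is a vertex, at most three mixed edges are marked at $\xi$. Any two of them span a $2$-cell and any three span a $3$-cell. So the fiber is a vertex, an edge or a triangle of $\Delta$.

Let $\xi$ lie in an open edge $g$. If $\xi$ is the mark of $g$, the fiber is a point. Otherwise choose an end $v$ of $g$ such that the mark of $g$, if there is one, is not on the closed arc from $\xi$ to $v$. If the segment of a $2$-cell $F\supset g$ contains $\xi$, then it lies in $g$, and the other edge of $F$ at $v$ is mixed and marked at $v$. This happens for at most two of the four $2$-cells around $g$, and never for two opposite ones. If it happens for two adjacent ones, their segments have the same ends and make up the whole polygon of the $3$-cell between them. The fiber is then an arc across this face. Otherwise it is a point.

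Let $\xi$ lie in an open $2$-cell $F$. Apart from the segment of $F$, it can only be covered by the face in an adjacent $3$-cell $C$ whose marks all lie in $F$. The vertices of $C$ outside $F$ span a connected graph, so they then have a common sign, say $-$. Each positive vertex of $F$ has a mixed edge leading into $C$, and the face covers once the part of $F$ on the positive side of its segment (all of $F$ if $F$ is not mixed). The other adjacent $3$-cell can therefore cover only the negative part. So the fiber is a point.

Inside an open $3$-cell, $\Psi$ is a cone over a boundary map whose fibers are points or arcs by the above.

A quotient of $S^2$ by an upper semicontinuous decomposition into non-separating continua is a sphere~\cite{Moore}. Finally, the same description shows that the fibers of $\Psi$ on $\Delta\cap H$ are connected.
\end{proof}

Call a line $L$ \emph{pinned} if all other lines meeting $L$ have their marks on $L$. Then $\gamma_H=L$ for both planes $H\supset L$, so $L\subset\Sigma$. Passing to the limit in (Y2), we obtain the following.

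\begin{lemma}\label{lemma:short}
Let $z'\in Y$ be close enough to $z$. If $z'$ has exactly one short line, then this line is pinned for $z$. If all lines of a plane $H$ are short for $z'$, then the surface of $z$ is $\Sigma=H$.\qed
\end{lemma}

Define the \emph{energy}
\[E(z):=\sum_H w_H\bigl(\operatorname{length}(\gamma_H)-2\pi\bigr).\]
It is nonnegative because $\gamma_H=-\gamma_H$. The term of $H$ vanishes if $w_H=0$, and also if some line $L\subset H$ has norm less than $w_H$, since then $\gamma_H=L$. In the remaining case, two choices of $\sigma$ differ on $H$ only at vertices where both lines of $H$ are marked. Changing the sign at such a vertex just exchanges two consecutive equal marks of $\gamma_H$. Thus $E$ does not depend on our choices. It is continuous on each closed set $Y_\sigma$, and hence on $Y$.

\section{Proof of Theorem~\ref{thm:four}}\label{sect:four}

\begin{definition}
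A point $z\in Y$ is \emph{movable} if there are a neighborhood $O$ of $z$, a number $\delta>0$ and a continuous map $\varphi:O\times[0,\delta]\to Y$ such that $\varphi(z',0)=z'$ and $E(\varphi(z',s))<E(z')$ for $s>0$.
\end{definition}

\begin{proposition}\label{prop:movable}
If $z$ is not movable then $\Sigma$ is a great sphere and $E(z)=0$.
\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $X$ be the space of odd real functions $f$ on the vertices with $\sign f\in\Ext$. Viewing sign vectors as functions gives an embedding $j$ of the order complex $|\Ext|$ into $X$. This is a homotopy equivalence. Indeed, each $f\in X$ is uniquely a positive combination of a chain of nonzero sign vectors ending in $\sign f$, and we can shrink to zero the coefficients of those not in $\Ext$. Note also that if $f,g\in X$ and $\sign f\leq\sign g$, then the segment $[f,g]$ lies in $X$.

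Let $X_0\subset X$ consist of the nonzero linear forms, so that $X_0\simeq S^3$. Fix four planes and send $f\in X$ to the linear form which agrees with $f$ at their triple intersections. This form is nonzero, since otherwise $\sign f$ would vanish on six lines not lying in one plane. So $X_0$ is a retract of $X$, and it suffices to deform $j$ into $X_0$.

By Lemma~\ref{lemma:contractible} we can construct, skeleton by skeleton, a map $\iota:|\Ext|\to Y$ sending each simplex with top element $\tau$ into $Y_\tau$. Then $j$ is linearly homotopic to $\xi\mapsto f_{\iota(\xi)}$. Consider the open set
\[Y_0:=\{z\in Y\mid \sign \ell\leq\sigma_z\text{ for some }\ell\in X_0\}.\]

\begin{claim}
$Y_0$ contains $\{E<\eta\}$ for some $\eta>0$.
\end{claim}
\begin{claimproof}
By compactness it is enough to consider $E(z)=0$. Such a point is not movable, so $\Sigma=\{\ell=0\}$ for some $\ell\in X_0$. Short lines lie in $\Sigma$. On every line $L\not\subset\Sigma$ we thus have $z_L=c_L\ell$ with $c_L\neq0$. The vertices and edges in the open hemisphere $\ell>0$ form a connected graph, so by (Y1) all $c_L$ have the same sign.
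\end{claimproof}

Every point of the compact set $\{E\geq\eta\}$ is movable. Taking $s$ to be a bump function, we obtain finitely many maps $Y\to Y$ homotopic to the identity. Each of them strictly decreases the energy of every point that it moves, and every point of $\{E\geq\eta\}$ is moved by one of them. Their composition $\Phi$ never increases $E$, and it decreases $E$ on $\{E\geq\eta\}$ by at least a fixed amount. Hence $\Phi^k(Y)\subset Y_0$ for large $k$.

For $z\in Y_0$, the forms $\ell\in X_0$ with $\sign\ell\leq\sigma_z$ make up a convex set, and each of them also serves for all nearby $z$. A partition of unity gives a continuous choice $\ell_z$, and the segment from $f_z$ to $\ell_z$ lies in $X$. This deforms $j$ into $X_0$, so $\Ext\simeq S^3$.

As $\Ext$ is connected, it remains to connect by mutations the fine localizations above a given $\tau\in\Ext$. If $\tau$ vanishes on at most one line, their mutation graph is a cube or the product of a cube and a cycle. Otherwise $\tau$ vanishes exactly on a plane, and we get the fine localizations of the rank three arrangement in that plane. These are connected by Theorem~\ref{thm:known} and the same argument.
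\end{proof}

\subsection{Saddle spheres}

The \emph{link} of a point of a polyhedral surface in $S^3$ is the spherical polygon formed by the unit tangent directions into the surface. The point is \emph{exposed} if its link lies in an open hemisphere. An open semicircle contained in the surface is a \emph{ridge} if, at each of its points, the link with the two directions of the semicircle removed lies in an open hemisphere. A \emph{lune} is a convex region of a great sphere bounded by two semicircles at an angle less than $\pi$. Their common ends are its \emph{tips}.

\begin{proposition}\label{prop:saddle}
Let $\Sigma=-\Sigma$ be an embedded polyhedral sphere in $S^3$ without exposed points. Then $\Sigma$ is a great sphere, or it contains a lune whose two sides are ridges.
\end{proposition}

The proof is a version of Cauchy's count of sign changes. The combination of such a count with Segre's theorem, which forces large flat faces on saddle spheres, comes from Panina~\cite{Panina}. Here the antipodal symmetry turns the count into an equality.

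\begin{proof}
Triangulate $\Sigma$, and let $G$ be the graph formed by the edges with dihedral angle different from $\pi$. We may assume that $G$ is nonempty. Label its edges by signs, according to whether they are convex or concave for a fixed side of $\Sigma$. The components of $\Sigma-G$ are called \emph{faces}, and each lies in a great sphere.

For a vertex $v$ of $G$, the corners of its link are the edges of $G$ at $v$, with these signs. The sides of the link are the face angles at $v$, so every face angle receives a weight. The total weight $\wt(v)$ at $v$ is at least $4$ by Lemma~\ref{lemma:polygon}.

For a face $F$, let $\delta(F)$ be the sum of $2-\text{weight}$ over its angles. This is even, because each boundary walk has an even number of sign changes. Every \emph{convex} angle, meaning one smaller than $\pi$, contributes at least $1$. There are twice as many angles as edges, so Euler's formula gives
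\begin{equation}\label{eq:count}
\sum_F\bigl(4\chi(F)-\delta(F)\bigr)=8+\sum_v\bigl(\wt(v)-4\bigr).
\end{equation}
A face with a positive term is thus a disc with at most two convex angles.

\begin{claim}
A face $F$ which is a disc is a lune or has at least three convex angles.
\end{claim}
\begin{claimproof}
We first check the following property.
\begin{itemize}
\item[$(*)$] No geodesic arc longer than $\pi$ has $F$ immediately on its left at all but finitely many points.
\end{itemize}
Otherwise take generic points $\pm y$ on such an arc. Then $F$ and $-F$ contain complementary half-discs at $y$, so $\Sigma$ is flat at $y$ and $F=-F$. But a disc has no free involution.

We prove the claim for all polygonal discs satisfying $(*)$, by induction on the number of angles larger than $\pi$. If there are none then $F$ is convex and is not a hemisphere, so we are done.

Otherwise take a generic geodesic through the vertex of such an angle, pointing into the angle in both directions, and extend it both ways up to the boundary. By $(*)$ we obtain two chords of total length at most $\pi$, and they end at interior points of edges. They cut $F$ into three discs to which the induction applies, each with exactly two new convex angles. The two outer discs are not lunes, since each chord is shorter than $\pi$. If the middle disc were a lune, its other side would be a semicircle in the boundary of $F$ which extends beyond its ends, contrary to $(*)$. So each of the three discs contains a convex angle of $F$.
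\end{claimproof}

Hence the positive terms on the left of~\eqref{eq:count} come from lunes with $\delta=2$. In such a lune the two tip angles have weight $1$, and all other angles equal $\pi$ and have weight $2$. Let $k$ be the number of these lunes. By~\eqref{eq:count}, $k\geq4$.

A lune, its antipode and its tips together contain a great circle, which is a simple closed curve on $\Sigma$ invariant under the antipodal map. The two sides of such a curve are exchanged by this map, so any two such curves meet. Distinct faces are disjoint, so all $k$ lunes have the same tips $\pm x$. Therefore $\wt(\pm x)\geq k$, and~\eqref{eq:count} yields
\[2k\ \geq\ 8+2(k-4)+\sum_{v\neq\pm x}\bigl(\wt(v)-4\bigr).\]
Thus $\wt(v)=4$ for all $v\neq\pm x$. The second part of Lemma~\ref{lemma:polygon} gives the ridge condition at every vertex on a side of one of our lunes. At interior points of edges of $G$ it is obvious.
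\end{proof}

\subsection{Moving the marks}

We return to a point $z\in Y$ and its surface $\Sigma$. Let $x$ be a mark, let $S$ be the set of lines marked at $x$, and assume that $z_L\neq0$ for $L\in S$. Call $x$ \emph{free} if $S$ contains all lines through $x$. If $x$ is not free then it is a vertex with $\sigma_z(x)\neq0$, and we replace it by $-x$ if necessary so that $\sigma_z(x)=+$.

For $L\in S$, let $r_L$ be the unit tangent vector of $L$ at $x$ along which $z_L$ decreases. For $z'$ near $z$, let $t_L$ be the signed distance from $x$ to the nearby mark of $L$, in the direction $r_L$. We will vary $t=(t_L)_{L\in S}$, keeping all norms and all marks of other lines fixed. Condition (Y1) says that $t\geq0$, or that $x$ is free and $t\leq0$.

Let $H$ be a plane containing a line of $S$. Denote by $L,L'$ the lines of $S$ in $H$, with $L=L'$ if there is only one. Let $u,u'$ be the unit directions in which $\gamma_H$ leaves $x$. If $x$ is not a vertex, they lie weakly on opposite sides of $L$. If $x$ is a vertex, the $2$-cells adjacent to the mixed edges show that
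\begin{equation}\label{eq:cones}
\begin{aligned}
u&\in\cone(r_L,-r_{L'}),& u'&\in\cone(r_{L'},-r_L)&&\text{if }L\neq L',\\
u&\in\cone(r_L,m),& u'&\in\cone(r_L,-m)&&\text{if }L=L',
\end{aligned}
\end{equation}
where $m$ is tangent to the other line of $H$ through $x$. To first order, the length of $\gamma_H$ near $x$ changes by
\[e_H(t):=|p-p'|-\<p,u\>-\<p',u'\>.\]
Here $(p,p')=(t_Lr_L,t_{L'}r_{L'})$ for $t\geq0$, and the two entries are exchanged for $t\leq0$. Put $e:=\sum_Hw_He_H$.

\begin{lemma}\label{lemma:criterion}
Suppose that $e(c)<0$ for some $c\geq0$ and, if $x$ is free, that $e(t)>0$ for all nonzero $t\leq0$. Move $t$ with velocity $c$ while $t\geq0$, and radially toward $0$ with unit speed otherwise. If this motion preserves {\rm(Y2)} near $z$, then $z$ is movable.
\end{lemma}

\begin{proof}
The motion is continuous in the initial point and in time, and it preserves (Y1). As $z'\to z$, the derivatives of the spherical lengths differ by $o(1)$ from those of the corresponding terms of $e_H$. Taking $-x$ into account, the right derivative of $E$ is at most $2e(c)+o(1)$ for $t\geq0$, by the triangle inequality. For nonzero $t\leq0$ it equals $-2e(t/|t|)+o(1)$, by homogeneity. Both are bounded above by a negative constant near $z$.
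\end{proof}

Say that $H$ is \emph{aligned} with a linear form $\lambda$ on its tangent plane at $x$ if $\lambda(u),\lambda(u')\geq0$ and $\lambda(r_L),\lambda(r_{L'})>0$.

\begin{lemma}\label{lemma:aligned}
Let $H$ be aligned with $\lambda$, and put $c_L:=1/\lambda(r_L)$ and $c_{L'}:=1/\lambda(r_{L'})$. If $\gamma_H$ is straight at $x$ then $e_H(c)=0$. If it has a corner at $x$ then $e_H(c)<0$, and $e_H(t)>0$ for all $t\leq0$ with $(t_L,t_{L'})\neq0$.
\end{lemma}

\begin{proof}
For a suitable unit vector $h\in\ker\lambda$, the vectors $h,u,r_L,r_{L'},u',-h$ occur weakly in this order in the half-plane $\lambda\geq0$. For $t=c$ we have $|p-p'|=\<p-p',h\>$, so
\[e_H(c)=\<p,h-u\>+\<p',-h-u'\>.\]
Both terms are nonpositive, and both vanish exactly when $u=h=-u'$.

Now let $t\leq0$ and suppose that there is a corner. From $|p-p'|\geq\frac12\<p-p',u-u'\>$ we get $e_H(t)\geq-\frac12\<p+p',u+u'\>$. This is positive because $-p$ and $-p'$ lie in the pointed cone spanned by $u,u'$ and are not both zero.
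\end{proof}

We need two more observations. First, for any $H$,
\begin{equation}\label{eq:straight}
\text{if $u'=-u$ then $e_H(t)\geq0$, with equality only if $p-p'\in\R u$.}
\end{equation}
Second, suppose that $\lambda(u),\lambda(u')\geq0$ and that $\lambda$ vanishes on no line of $H$ through $x$. By~\eqref{eq:cones}, $\lambda(r_L)$ and $\lambda(r_{L'})$ have the same sign, and this sign is $+$ in the second case of~\eqref{eq:cones}. If $x$ is free, passing to $-x$ reverses the directions $u,u'$ and keeps the vectors $r_L$, so we can again make the sign $+$.

\begin{lemma}\label{lemma:moves}
The point $z$ is movable in each of the following cases.
\begin{enumerate}
\item $\Sigma$ is not a plane of the arrangement, and at some mark $x$ there is a linear form $\lambda$ on the tangent space which is nonnegative on the link of $\Sigma$, is positive on one of the directions $u,u'$ of some curve, and vanishes on no line through $x$.
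\item $\Sigma$ is not a plane of the arrangement, and some curve has a corner at a vertex $x$ with $|S|=1$.
\item $\Sigma$ is a plane $H$ of the arrangement, and $E(z)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first two cases no pinned line passes through $x$. In (1) it would lie in $\Sigma$, forcing $\lambda$ to vanish on it, and in (2) it would force $|S|\geq2$. So no line of $S$ meets a pinned line, and by Lemma~\ref{lemma:short}, (Y2) does not restrict $t$.

(1) By the second observation we may assume that all planes containing a line of $S$ are aligned with $\lambda$. One of their curves has a corner, so $e(c)<0$ by Lemma~\ref{lemma:aligned}. Let $x$ be free and $t\leq0$. All terms of $e(t)$ are nonnegative. If they all vanish, then $t$ vanishes on the lines in the plane of that corner. It vanishes on the remaining line, if there is one, by Lemma~\ref{lemma:aligned} or by~\eqref{eq:straight}, since straight curves are tangent to $\ker\lambda$. Now apply Lemma~\ref{lemma:criterion}.

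(2) Let $S=\{L\}$, and take $\lambda$ positive on $r_L$ and zero on the other two lines through $x$. Both planes containing $L$ are aligned with $\lambda$ by~\eqref{eq:cones}. So $e(c)<0$, and $x$ is not free.

(3) For $H'\neq H$ the curve $\gamma_{H'}$ is the line $H\cap H'$. Hence $w_H>0$ and $\gamma_H$ has a corner $x$. In particular no line is pinned. For $z'$ near $z$, the lines of $H$ have equal norms and all other lines have norm $1$. If $x$ is a vertex, the line $T\not\subset H$ through $x$ belongs to $S$, and (Y2) requires at most that $t_T=0$.

Choose a generic $\lambda$ on the tangent plane of $H$ which is positive on the two directions of $\gamma_H$. We may assume that $H$ is aligned with it. Define $c$ on the lines of $H$ as in Lemma~\ref{lemma:aligned}, and put $c_T:=0$. The motion then preserves (Y2). We have $e_H(c)<0$, while $e_{H'}(c)=0$ for $H'\neq H$ because the marks slide along $\gamma_{H'}$. If $x$ is free and $t\leq0$, all terms of $e(t)$ are nonnegative. If they vanish, then $t$ vanishes on the lines of $H$ by Lemma~\ref{lemma:aligned}, and $t_T=0$ by~\eqref{eq:straight}.
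\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:movable}]
Let $z$ be not movable. Suppose that $\Sigma$ is a great sphere. If it is a plane of the arrangement then $E(z)=0$ by Lemma~\ref{lemma:moves}(3). If it is not, then each $\gamma_H$ is the great circle $\Sigma\cap H$, and again $E(z)=0$. So assume that $\Sigma$ is not a great sphere.

A point of $\Sigma$ which is not a mark is not exposed, since it is interior to a segment in $\Sigma$ or is the center of a face. An exposed mark would admit a form $\lambda$ as in Lemma~\ref{lemma:moves}(1). Thus Proposition~\ref{prop:saddle} applies and gives a lune bounded by ridges $R_1$ and $R_2$.

Let $D$ be a plane of the arrangement which avoids the tips. It crosses $R_i$ at a point $y_i$.

\begin{claim}
The curve $\gamma_D$ has a corner at $y_i$. In particular, some line of $D$ is marked at $y_i$.
\end{claim}
\begin{claimproof}
If $y_i\notin\gamma_D$, the connected fiber $\Psi^{-1}(y_i)$ lies in one of the two open discs of $\Delta-D$. Then $\Sigma$ lies weakly on one side of $D$ near $y_i$, although $R_i$ crosses $D$. So $y_i\in\gamma_D$. The two directions of $\gamma_D$ at $y_i$ are not tangent to $R_i$, so they lie in an open hemisphere.
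\end{claimproof}

If some $R_i$ is not contained in a line of the arrangement, then the ridge condition at $y_i$ provides an open set of forms vanishing along $R_i$ and positive on the rest of the link. A generic one satisfies Lemma~\ref{lemma:moves}(1), a contradiction.

So $R_i\subset L_i$ for two lines $L_1,L_2$. They meet at the tips, which are therefore vertices, and they lie in a common plane $A$. There are $n-3\geq3$ choices of $D$, and we pick one for which $L_i$ is not marked at $y_i$ for $i=1,2$. The line $A\cap D$ passes through $y_1$ and $y_2$ and is marked at no more than one of them. At the other one we have $|S|=1$, contradicting Lemma~\ref{lemma:moves}(2).
\end{proof}

This completes the proof of Theorem~\ref{thm:four}.

\section{Proof of Theorem~\ref{thm:five}}\label{sect:five}

As in the constructions of Santos~\cite{Santos} and Liu~\cite{Liu}, we look for a family of signs none of which can be the first to change. We will find a set $N$ of positive vertices, each lying on a line between two others.

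Let $r=m+3$ with $m\geq2$. In the hyperplane $x_0=1$ of $\R^r$, take the product of an $m$-simplex with vertices $p_i$, $i\in\Z_{m+1}$, and a triangle with vertices $q_j$, $j\in\Z_3$. Slightly perturb its $r+1$ facet forms so that, among these forms and $x_0$, any $r$ are independent. The polytope is simple, so its vertices $P_{ij}\approx(1,p_i,q_j)$ and its quadrilateral faces
\[F_{ij}\approx[p_i,p_{i+1}]\times[q_j,q_{j+1}]\]
persist. We project everything to $S^{r-1}$.

Extend the edge from $P_{ij}$ through $P_{i+1,j}$ until it meets the equator $x_0=0$ at a point $Q_{ij}$. Likewise extend the edge from $P_{ij}$ through $P_{i,j+1}$ to a point $R_{ij}$. The span of $F_{ij}$ meets the equator in a great circle $\Lambda_{ij}$. This circle contains two distinct points $Q_{ij},Q_{i,j+1}$ near the direction $p_{i+1}-p_i$, and two distinct points $R_{ij},R_{i+1,j}$ near the direction $q_{j+1}-q_j$. Let $I_{ij}\subset\Lambda_{ij}$ be the shortest arc containing these four points. Its length is less than $\pi$.

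By genericity, two of the circles meet only if their quadrilaterals lie in a common three-dimensional face, that is, share an edge. They then meet in the corresponding pair $\pm Q$ or $\pm R$.

\begin{claim}
Each of the points $Q_{ij}$, $R_{ij}$ is an end of one of the two arcs containing it and is interior to the other.
\end{claim}
\begin{claimproof}
For fixed $j$, the points $R_{ij}$ form a small closed polygon. Its $i$-th side lies on $I_{ij}$ and is nearly parallel to $p_{i+1}-p_i$. Up to scale, the only linear relation among these vectors is that their sum is zero. So either all sides of the polygon point toward the far ends of their arcs, or all point away from them. The same argument applies to the points $Q_{ij}$ for fixed $i$.
\end{claimproof}

Let $W_{ij}$ be the $(r-2)$-dimensional space spanned by $x_0$ and the $r-3$ facet forms vanishing on $F_{ij}$. Choose a generic form $C_{ij}\in W_{ij}$ in which $x_0$ has coefficient $1$. Our arrangement consists of the facet forms and the forms $C_{ij}$, so it has $(r+1)+3(m+1)=4r-5$ elements.

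Take at most $r-1$ elements from among these forms and $x_0$. Any subfamily containing some $C_{ij}$ is drawn from subspaces spanning at least $r-2$ dimensions, with equality only if the subfamily lies in $W_{ij}$. By Rado's theorem on independent representatives, our elements are therefore independent, unless they are $x_0$, $C_{ij}$ and the facet forms of $F_{ij}$. Thus any $r-1$ forms of the arrangement are independent, and the only lines contained in the equator are the circles $\Lambda_{ij}$.

Define signs on the vertices as follows.
\begin{itemize}
\item Off the equator, put $\sigma:=\sign x_0$.
\item On $\Lambda_{ij}$, let $\sigma$ be the sign of a generic linear form positive on $I_{ij}$.
\item On all remaining antipodal pairs, choose opposite nonzero signs arbitrarily.
\end{itemize}
These rules agree where two circles meet. Every other line meets the equator in only one antipodal pair. Hence $\sigma$ is a fine localization. Under any small perturbation of the forms, each new vertex is close to an old one and inherits its sign, and the result is again a fine localization.

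Let $\psi_{ij}$ be a linear form equal to $1$ at both ends of $I_{ij}$. It is larger than $1$ in the interior of $I_{ij}$. Replace $C_{ij}$ by $C_{ij}+\varepsilon\psi_{ij}$ for a small $\varepsilon>0$. If $Q\in I_{ij}$ is one of our points, the new form vanishes on the extended edge through $Q$ at height
\[x_0=-\varepsilon\psi_{ij}(Q)+O(\varepsilon^2).\]
By the claim, $Q$ gives rise to two vertices on this extended edge. First comes a vertex $Q'$ on the arc which ends at $Q$, and then a vertex $Q''$ on the arc which passes through $Q$. Define $R'$ and $R''$ in the same way. We now have three kinds of quadruples, each lying in the stated order on an arc of a line, of length less than $\pi$:
\begin{gather*}
(P_{ij},\,P_{i+1,j},\,Q'_{ij},\,Q''_{ij}),\qquad (P_{ij},\,P_{i,j+1},\,R'_{ij},\,R''_{ij}),\\
(Q',\,Q'',\,R'',\,R').
\end{gather*}
The last one comes from the four points of an arc $I_{ij}$. Finally, perturb all forms by a much smaller amount so that any $r$ of them become independent. The quadruples persist, and the forms now come from a generic configuration $\VC$ of $4r-5$ vectors in $\R^{3r-5}$.

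Let $N$ be the set of all vertices in these quadruples. Each of them is one of the two middle vertices of some quadruple, and $\sigma$ is positive on $N$.

\begin{claim}
If $\tau\leq\tau'$ in $\Ext$ and $\tau'$ is positive on $N$, then so is $\tau$.
\end{claim}
\begin{claimproof}
We have $\tau\geq0$ on $N$. If $\tau$ vanishes at a middle vertex of a quadruple, it therefore vanishes on the whole quadruple. A zero anywhere in $N$ thus spreads to some $P_{ij}$, and then to all of them.

Let $e$ be the new element of the oriented matroid extension defined by $\tau$. It lies in the closure of any $m$ facet forms of the simplex together with any two facet forms of the triangle. Consider the basis consisting of all $m+1$ forms of the first kind and two of the second. The fundamental circuit of $e$ avoids each form of the first kind, so $e$ lies in the closure of the two forms of the second kind. Similarly $e$ lies in the closure of $m$ forms of the first kind. These $m+2$ forms are independent, so $e$ is a loop and $\tau=0$, a contradiction.
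\end{claimproof}

The localizations which are positive on $N$ thus form a union of connected components of $\Ext$. This union contains $\sigma$ but not $-\sigma$, so $\Til(\VC)$ is disconnected. Two fine localizations related by a mutation have a common lower bound in $\Ext$, so no sequence of mutations leads from $\sigma$ to $-\sigma$.\qed

\end{document}
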